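# Beyond product distributions: the capacity of a four-node deterministic relay network is uncomputable

Claude

*Autonomous unpublished manuscript*

## Abstract

Avestimehr, Diggavi and Tse showed that a deterministic relay network achieves the cut-set expression for product input distributions. Later schemes improved this rate, but the capacity remained open. We show that every computable lower bound, including the known single-letter formulas, is beaten by arbitrarily many bits on some four-node network. On that network, zero-error codes whose relays rearrange symbols across time attain the cut-set bound.

A multi-letter form of the Avestimehr–Diggavi–Tse rate equals capacity for every deterministic network. We prove that it cannot be replaced by any computable expression: approximating the capacity of a four-node network to within one bit is equivalent to the halting problem. For one destination, four is the smallest number of nodes at which this happens.

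## 1. Introduction

A *deterministic relay network* $G$ has finitely many nodes, finite alphabets, a source $S$, and one or more destinations that want the same message. At each time, node $j$ sends a symbol $x_j$ depending on its past receptions, and on the message if $j=S$. It receives $y_j=g_j((x_i)_i)$. An algorithm is given $G$ as the finite list of values of the functions $g_j$.

The capacity $C(G)$ is the supremum of the rates achievable with vanishing average error. Logarithms are binary. A *cut* is a set $\Omega$ of nodes that contains $S$ and omits some destination. The main theorem of Avestimehr, Diggavi and Tse [1] is

$$
C\ \ge\ R_{\rm ADT}:=\max_{\prod_j p(x_j)}\ \min_\Omega H(Y_{\Omega^c}\mid X_{\Omega^c}). \tag{1}
$$

Maximizing over all joint distributions instead gives the cut-set upper bound $C_{\rm cut}$.

A *diamond* is a network with four nodes $S,1,2,D$, in which $y_1,y_2$ are functions of $x_S$ and $y_D$ is a function of $(x_1,x_2)$. The source receives nothing and the destination sends nothing.

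### Previous results

Noisy network coding [2] extends (1) to noisy networks. Distributed decode–forward, due to Lim, Kim and Kim [3], improves (1) to

$$
C\ \ge\ \max_{p((x_j)_j)}\ \min_\Omega\Big[H(X_{\Omega^c},Y_{\Omega^c})-\sum_{j\in\Omega^c}H(X_j)\Big]. \tag{2}
$$

For diamonds, the hybrid coding bound of Minero, Lim and Kim [4, Corollary 4] improves (1) in another way, by allowing distributions $p(x_S)p(x_1|y_1)p(x_2|y_2)$. Further bounds use auxiliary variables [5, 6].

For three nodes and one destination, $C=C_{\rm cut}$. This is due to El Gamal and Aref [7]. When the destination also transmits, it follows from [3, Theorem 1] with $U_j=Y_j$ and $Q=X_D$.

Undecidability is known for exact solvability of multi-source network coding [8] and for exact membership in the closure of the entropy cone [9]. These results use unboundedly many nodes or variables, and they do not rule out approximation. Uncomputability is also known for channels with memory [10]. To my knowledge, no previous result rules out approximating the capacity of finite memoryless networks.

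### The new result

A *depth-$k$ strategy* for node $j$ is a list of maps $\mathcal Y_j^{i-1}\to\mathcal X_j$, $1\le i\le k$. A choice of strategy $A_j$ at each node determines all received blocks $Y_j^k$. Define

$$
R_k(G)=\frac1k\max_{\prod_j p(a_j)}\ \min_\Omega H(Y^k_{\Omega^c}\mid A_{\Omega^c}),\qquad\text{so that } R_1=R_{\rm ADT}.
$$

Call a real function of $G$ *computable* if an algorithm approximates it to any requested precision. By grid search, $C_{\rm cut}$, (1), (2), the hybrid coding bound and each $R_k$ are computable. So is any such entropy optimization whose auxiliary alphabets and number of letters are bounded by computable functions of $G$. So is the maximum of finitely many of these.

**Theorem 1.**

**(a)** For every deterministic relay network, $C=\sup_k R_k$.

**(b)** Let $L$ be any computable lower bound on the capacity of diamonds, and let $\Delta$ be a positive integer. From $\Delta$ and a program for $L$, one can construct a diamond $G$ with

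$$
\sup_k R_k(G)=C(G)=C_{\rm cut}(G)\ >\ L(G)+\Delta .
$$

Every rate below $C(G)$ is achieved with zero error by relays that only copy and rearrange symbols and append fixed labels.

**(c)** For every fixed $\Delta>0$, approximating the capacity of a diamond to within $\Delta$ bits is Turing-equivalent to the halting problem. It is also undecidable whether a diamond satisfies $C=C_{\rm cut}$.

Part (a) is a routine use of Shannon strategies (compare [11]). The new results are (b) and (c). Part (b) improves on (1), on (2), and on every other computable achievable rate. Part (c) shows that the supremum in (a) cannot be removed, or cut off at any computable depth. It also shows that every computable upper bound is loose by arbitrarily many bits on some diamond.

The proof uses one deep external result, due to Bowen, Chapman, Lubotzky and Vidick, stated below as Theorem 5. Sections 3 and 4 construct networks in which every code of nearly full rate yields a fixed wiring of symbols. Section 5 makes these wirings encode actions of a free group. Section 6 combines the two steps.

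The networks have very large alphabets, and the gaps are additive. Formulas whose auxiliary variables have no computable cardinality bound are not excluded.

## 2. Two elementary formulas

**Proof of Theorem 1(a).** Treat $k$ uses of $G$ as one use of a deterministic network with inputs $A_j$ and outputs $Y_j^k$. Applying (1) to this network gives $R_k\le C$.

Conversely, take a code of length $k$ with $M$ messages and error probability at most $1/2$. At least $M/2$ messages are decoded correctly by all destinations. Let $A_S$ be uniform on the source strategies of these messages, and give every other node its fixed strategy. For any cut $\Omega$ and any destination $D\notin\Omega$,

$$H(Y^k_{\Omega^c}\mid A_{\Omega^c})\ge H(Y_D^k)\ge\log M-1.$$

Hence $R_k\ge(\log M-1)/k$, and $\sup_kR_k\ge C$. ∎

In a diamond, arbitrary maps $f_j:\mathcal Y_j^n\to\mathcal X_j^n$ for $j=1,2$ induce an end-to-end map $\mathcal X_S^n\to\mathcal Y_D^n$. Let $M_n$ be the largest possible size of its image. Let $G^k$ be the diamond that makes $k$ parallel uses of $G$ per time step, on the same four nodes.

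**Lemma 2.** For a diamond,

$$C=\sup_n\frac{\log M_n}{n}=\lim_{n\to\infty}\frac{\log M_n}{n}.$$

Moreover, $C(G^k)=kC(G)$ and $C\le C_{\rm cut}\le\log|\mathcal X_S|$.

*Proof.* Concatenation gives $M_{n+n'}\ge M_nM_{n'}$, so the supremum equals the limit. A length-$n$ code decodes at most $M_n$ messages correctly, which bounds $C$ from above. If each relay applies $f_j$ to its previous block, then $b+1$ blocks carry $b\log M_n$ bits with zero error. Letting $b\to\infty$ bounds $C$ from below.

The second claim follows from $M_n(G^k)=M_{nk}(G)$. The last follows from the cut $\{S\}$. ∎

## 3. Table networks

A *gate* $\Gamma$ consists of:

- *types* $s=0,\dots,m$, with alphabets $\Sigma_s$ of sizes $2\le q_0<q_1<\dots<q_m$;
- a finite set $P$ of *ports*, with $\mu_s\ge1$ ports of type $s$;
- a finite nonempty set $\Lambda$ of *labels*;
- a function $\Gamma(c,t)$ of a label $c\in\Lambda$ and port values $t\in\prod_{p\in P}\Sigma_p$, taking values in a finite set that contains an erasure symbol $\bot$.

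For any object that has a type, notation such as $\Sigma_p$ or $\mu_v$ refers to that type.

For an integer $K\ge1$, the *table network* $G(\Gamma,K)$ is the following diamond.

- The source sends a symbol $z_s\in\Sigma_s$ for each type and a table $x_p:\Sigma_p\to\{0,1\}^K$ for each port.
- Relay 1 receives all the tables $x$. It sends tables $x'$ of the same shape and a label $c$.
- Relay 2 receives $z$ and, for each port $p$ of each type $s$, the entry $x_p(z_s)$. It sends port values $t$ and strings $y'_p\in\{0,1\}^K$ for $p\in P$.
- The destination receives $(x',\Gamma(c,t))$ if $y'_p=x'_p(t_p)$ for all $p$ and $\Gamma(c,t)\ne\bot$. Otherwise it receives $\bot$.

The relays thus hold the correlation familiar from oblivious transfer. To use a port value, relay 2 must know the corresponding entry of the table sent by relay 1.

One source letter contains $\beta=\sum_s\mu_sq_s$ table cells. Its total size in bits is

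$$B_K=K\beta+\sum_s\log q_s .$$

### Wirings

Fix a block length $n$. Call the elements of $[n]$ *positions*, those of $V=[n]\times\{0,\dots,m\}$ *variables*, and those of $U=[n]\times P$ *slots*. A source word has one symbol $z_v$ per variable and one table $x_u$ per slot. Put $\mathcal Z=\prod_{v\in V}\Sigma_v$.

A *wiring* is a map $\Phi:\mathcal Z\to\prod_{u\in U}\Sigma_u$ of the form

$$\Phi(z)_u=\gamma_u(z_{\pi(u)}).$$

Here $\pi:U\to V$ preserves types, $|\pi^{-1}(v)|=\mu_v$ for every $v$, and each $\gamma_u$ is a permutation of $\Sigma_u$.

For $c\in\Lambda^n$, let $\Gamma^n(c,t)$ be the word obtained by applying $\Gamma$ at each position. With $Z$ uniform on $\mathcal Z$, the *defect* of $(n,\Phi,c)$ is

$$
\frac1n\Big[H\big(Z\mid\Gamma^n(c,\Phi Z)\big)+\mathbb E\,\#\{i:\Gamma^n(c,\Phi Z)_i=\bot\}\Big].
$$

Let $\operatorname{def}(\Gamma)$ be the infimum of the defect over all $(n,\Phi,c)$. It does not involve $K$.

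**Theorem 3.** For every gate $\Gamma$:

1. $C(G(\Gamma,K))\ge B_K-K\beta\operatorname{def}(\Gamma)$ for all $K$. In particular, if $\operatorname{def}(\Gamma)=0$, then $C=C_{\rm cut}=B_K$ for all $K$.
2. If $\operatorname{def}(\Gamma)>0$, then $C(G(\Gamma,K))<B_K$ for all sufficiently large $K$.

**Proof of part 1.** Fix $(n,\Phi,c)$ with defect $\delta$. Since $|\pi^{-1}(i,s)|=\mu_s$, there is a bijection $\hat\pi:U\to U$ that maps each $\pi^{-1}(i,s)$ onto the slots of type $s$ at position $i$.

Relay 1 sends the labels $c$ and the tables $x'_u=x_{\hat\pi(u)}\circ\gamma_u^{-1}$. Relay 2 sends $t=\Phi(z)$ and $y'_u=x_{\hat\pi(u)}(z_{\pi(u)})$, which it has received. Then $y'_u=x'_u(t_u)$ for all $u$.

The destination's word $Y$ therefore reveals $\Gamma^n(c,\Phi z)$ and all tables except those sent at erased positions. For a uniform source word $(X,Z)$,

$$
H(X,Z\mid Y)\le H\big(Z\mid\Gamma^n(c,\Phi Z)\big)+K\beta\,\mathbb E\,\#\{\text{erasures}\}\le K\beta\delta n .
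$$

Thus $\log M_n\ge H(Y)\ge n(B_K-K\beta\delta)$, and Lemma 2 applies. If $\delta=0$, the end-to-end map is injective. ∎

## 4. Codes of nearly full rate yield wirings

### 4.1 A lemma on product spaces

Let $f$ be a function of independent random variables $(Z_v)_{v\in V}$ with finitely many values. Identify these values with orthonormal vectors. Write $f=\sum_{I\subseteq V}f_I$ for the Efron–Stein decomposition: $f_I$ depends only on $Z_I$ and has mean zero in each coordinate of $I$. The terms are orthogonal, and $\sum_I\|f_I\|^2=1$.

If $\tilde Z$ is obtained from $Z$ by resampling the coordinates in $V_1\subseteq V$, then

$$
\Pr[f(Z)\ne f(\tilde Z)]=1-\mathbb E\langle f(Z),f(\tilde Z)\rangle=\sum_{I\cap V_1\ne\emptyset}\|f_I\|^2. \tag{3}
$$

The next lemma is a version of the Friedgut–Kalai–Naor theorem [14]. We include a short proof.

**Lemma 4.** Let $\eta=\sum_{|I|\ge2}\|f_I\|^2$. There are a coordinate $v$ and a function $\varphi$ with $\Pr[f(Z)\ne\varphi(Z_v)]\le8\sqrt\eta$.

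*Proof.* Partition $V=V_1\sqcup V_2$. Take independent samples $\alpha,\alpha',\alpha''$ of $Z_{V_1}$ and $\zeta,\zeta',\zeta''$ of $Z_{V_2}$. Put

$$
\partial(\alpha,\alpha';\zeta,\zeta')=f(\alpha,\zeta)-f(\alpha',\zeta)-f(\alpha,\zeta')+f(\alpha',\zeta').
$$

Only the terms $f_I$ with $I$ meeting both parts survive in $\partial$, and their four copies are orthogonal. So $\mathbb E|\partial|^2\le4\eta$. Since $\partial$ has integer coordinates, $\Pr[\partial\ne0]\le4\eta$.

The events $E_1=\{f(\alpha,\zeta'')\ne f(\alpha',\zeta'')\}$ and $E_2=\{f(\alpha'',\zeta)\ne f(\alpha'',\zeta')\}$ are independent. Suppose both occur and

$$\partial(\alpha,\alpha';\zeta,\zeta'')=\partial(\alpha,\alpha'';\zeta,\zeta')=0.$$

Then $f(\alpha,\zeta)$ differs from both $f(\alpha',\zeta)$ and $f(\alpha,\zeta')$, so $\partial(\alpha,\alpha';\zeta,\zeta')\ne0$. Hence on $E_1\cap E_2$ one of these three differences is nonzero, and $\Pr[E_1]\Pr[E_2]\le12\eta$.

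Let $a_v=\|f_{\{v\}}\|^2$, $a=\sum_va_v$ and $a_*=\max_va_v$. By (3),

$$\Big(\sum_{v\in V_1}a_v\Big)\Big(\sum_{v\in V_2}a_v\Big)\le12\eta.$$

Averaging over a uniformly random partition gives $a^2-\sum_va_v^2\le48\eta$. The left side is at least $a(a-a_*)\ge(a-a_*)^2$, so $a-a_*\le7\sqrt\eta$.

Choose $v$ with $a_v=a_*$, and let $\varphi(Z_v)$ be a most likely value of $f$ given $Z_v$. The largest entry of a probability vector is at least the sum of the squared entries. Therefore

$$
\Pr[f\ne\varphi(Z_v)]\le1-\big\|\mathbb E[f\mid Z_v]\big\|^2=a-a_*+\eta\le8\sqrt\eta .\qquad∎
$$

### 4.2 Proof of Theorem 3, part 2

Suppose $C(G(\Gamma,K))=B_K$ for infinitely many $K$. We show that $\operatorname{def}(\Gamma)=0$.

For each such $K$, Lemma 2 gives a length $n\ge K$, relay maps, and a set $\mathcal M$ of source words $(x,z)$ with distinct destination words, such that

$$|\mathcal M|\ge2^{nB_K-n/K}.$$

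In this proof, implied constants depend only on $\Gamma$. The notation $o(n)$ means a quantity bounded in absolute value by $\varepsilon_Kn$, where $\varepsilon_K$ depends only on $\Gamma$ and $K$ and tends to $0$ as $K\to\infty$. Define

$$
d_\mu(z,\tilde z)=\sum_{v\in V}\mu_v\mathbf 1[z_v\ne\tilde z_v],\qquad d(t,\tilde t)=\sum_{u\in U}\mathbf 1[t_u\ne\tilde t_u].
$$

**Step 1: fixing the tables.** The *signature* of $(x,z)\in\mathcal M$ is $\tau=(z,t,c,\omega)$. Here $t$ and $c$ are the port values and labels sent by the relays, and $\omega\subseteq[n]$ is the set of erased positions. There are at most $2^{hn}$ signatures, where $h$ does not depend on $K$. Let $E_\tau$ be the set of $x$ for which $(x,z)$ lies in $\mathcal M$ and has signature $\tau$.

Let $N=n\beta$ be the number of cells in a block, and put $\theta=(2h+2)n$. Call $x$ *bad* if it lies in some intersection $E_\tau\cap E_{\tilde\tau}$ with fewer than $2^{KN-\theta}$ elements. We allow $\tau=\tilde\tau$.

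There are at most $2^{2hn}2^{KN-\theta}=2^{KN-2n}$ bad $x$. They account for at most $2^{nB_K-2n}\le|\mathcal M|/2$ source words. By averaging, there is an $x^*$ that is not bad and for which

$$
\mathcal C=\{z:(x^*,z)\in\mathcal M\}\quad\text{satisfies}\quad|\mathcal C|\ge2^{-n/K-1}|\mathcal Z|. \tag{4}
$$

Fix $x^*$. This fixes everything relay 1 sends, including the label word $c$. For $z\in\mathcal C$, let $F(z)$ be the port values sent by relay 2 on the source word $(x^*,z)$, and let $\omega(z)$ be the erased set.

**Step 2: $F$ is nearly an isometry.** We claim that for all $z,\tilde z\in\mathcal C$,

$$
|\omega(z)|=O(n/K),\qquad\big|d(Fz,F\tilde z)-d_\mu(z,\tilde z)\big|=O(n/K). \tag{5}
$$

Let $\tau,\tilde\tau$ be the signatures of $(x^*,z)$ and $(x^*,\tilde z)$. Let $X$ be uniform on $E_\tau\cap E_{\tilde\tau}$, and let $X'$ be the tables that relay 1 sends on receiving $X$. Since $x^*$ is not bad, $H(X)\ge KN-\theta$.

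Given $\tau$, the destination's word is determined by the tables sent outside $\omega(z)$. Words of $\mathcal M$ have distinct destination words, so these tables determine $X$. It follows that $H(X')\ge KN-\theta$ and $K\beta(n-|\omega(z)|)\ge KN-\theta$. The second inequality gives the first claim in (5).

Each cell holds $K$ bits. Hence for every set $A$ of cells,

$$
K|A|-\theta\le H(X_A)\le K|A|,\qquad K|A|-\theta\le H(X'_A). \tag{6}
$$

Let $I,\tilde I$ be the sets of source cells selected by $z,\tilde z$. Each contains one cell per table, so

$$|I\cup\tilde I|=|U|+d_\mu(z,\tilde z),\qquad|I\cap\tilde I|=|U|-d_\mu(z,\tilde z).$$

Let $J,\tilde J$ be the sets of cells selected by $Fz,F\tilde z$ at positions outside $\omega(z),\omega(\tilde z)$ respectively. Then

$$
|J\cup\tilde J|\ge|U|+d(Fz,F\tilde z)-O(n/K),\qquad|J\cap\tilde J|\ge|U|-d(Fz,F\tilde z)-O(n/K).
$$

On the source word $(X,z)$, relay 2 sees only $(z,X_I)$ and correctly supplies $X'_J$. So $X'_J$ is a function of $X_I$. Likewise $X'_{\tilde J}$ is a function of $X_{\tilde I}$. Using (6),

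$$
K|J\cup\tilde J|-\theta\le H(X'_{J\cup\tilde J})\le H(X_{I\cup\tilde I})\le K|I\cup\tilde I|.
$$

The variable $X'_{J\cap\tilde J}$ is a function of each of $X_I$ and $X_{\tilde I}$, so its entropy is at most their mutual information. Thus

$$
K|J\cap\tilde J|-\theta\le H(X_I)+H(X_{\tilde I})-H(X_{I\cup\tilde I})\le K|I\cap\tilde I|+\theta.
$$

Dividing these two inequalities by $K$ gives both directions of the second claim in (5).

**Step 3: extending $F$.** Let $\nu(z)$ be a point of $\mathcal C$ that differs from $z$ in the fewest positions, and let $\rho(z)$ be that number of positions. Changing one position of $z$ changes $\rho$ by at most one. McDiarmid's inequality [15] gives

$$\Pr[\rho(Z)=0]\le\exp\big(-2(\mathbb E\rho(Z))^2/n\big).$$

By (4) and $n\ge K$, we get $\mathbb E\rho(Z)=O(n/\sqrt K)=o(n)$.

Put $\bar F=F\circ\nu$. By (5) and the triangle inequality, every coupling of two uniform elements $Z,\tilde Z$ of $\mathcal Z$ satisfies

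$$
\mathbb E\,d(\bar FZ,\bar F\tilde Z)=\mathbb E\,d_\mu(Z,\tilde Z)+o(n). \tag{7}
$$

**Step 4: almost every slot reads one variable.** Let $f^u(z)=\bar F(z)_u$ and $\eta_u=\sum_{|I|\ge2}\|f^u_I\|^2$. Apply (7) to two couplings. In the first, each variable is resampled independently with probability $1/2$. In the second, all variables are resampled.

The value of $\mathbb E\,d_\mu$ for the second coupling is exactly twice that for the first. Subtract the second identity from twice the first and use (3):

$$
\sum_{u\in U}\ \sum_{I\ne\emptyset}\big(1-2^{1-|I|}\big)\|f^u_I\|^2=o(n).
$$

The coefficient is $0$ for $|I|=1$ and at least $1/2$ for $|I|\ge2$. So $\sum_u\eta_u=o(n)$, and Cauchy–Schwarz gives $\sum_u\sqrt{\eta_u}=o(n)$.

By Lemma 4, there are a map $\pi:U\to V$ and functions $\varphi_u:\Sigma_{\pi(u)}\to\Sigma_u$ such that $\Psi(z)_u=\varphi_u(z_{\pi(u)})$ satisfies $\mathbb E\,d(\bar FZ,\Psi Z)=o(n)$. In particular, (7) also holds with $\Psi$ in place of $\bar F$.

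**Step 5: turning $\Psi$ into a wiring.** Let $\kappa_u\le1$ be the probability that $\varphi_u$ takes different values on a uniformly random pair of distinct symbols. For $V'\subseteq V$, form $\tilde Z$ by replacing each $Z_v$ with $v\in V'$ by a uniformly random different symbol. Then $\tilde Z$ is uniform, and (7) gives

$$
\sum_{u\in\pi^{-1}(V')}\kappa_u=\sum_{v\in V'}\mu_v+o(n).
$$

Taking $V'=V$ shows that $\sum_u(1-\kappa_u)=o(n)$. A non-injective $\varphi_u$ has $1-\kappa_u\ge q_m^{-2}$, so all but $o(n)$ of the maps $\varphi_u$ are injective. It also follows that, uniformly in $V'$,

$$
|\pi^{-1}(V')|=\sum_{v\in V'}\mu_v+o(n). \tag{8}
$$

Let $U_{\le s}$ and $V_{\le s}$ be the slots and variables of type at most $s$. Alphabet sizes increase strictly with type. So if $\varphi_u$ is injective, the type of $\pi(u)$ is at most that of $u$. Thus $\pi^{-1}(V_{\le s})$ contains all but $o(n)$ elements of $U_{\le s}$. By (8), the two sets have the same size up to $o(n)$, so their symmetric difference has size $o(n)$.

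This holds for every $s$. Hence for all but $o(n)$ slots, $\pi$ preserves the type and $\varphi_u$ is a permutation. Disconnect the exceptional slots from their variables.

Next apply (8) to the set of variables with $|\pi^{-1}(v)|>\mu_v$. It shows that disconnecting $o(n)$ further slots leaves at most $\mu_v$ slots at each $v$. Each type $s$ has $n\mu_s$ slots and $n$ variables. So the disconnected slots can be reconnected within their types, with identity permutations, to give exactly $\mu_v$ slots at each $v$.

The result is a wiring $\Phi$ with

$$\mathbb E\,d(\bar FZ,\Phi Z)=o(n). \tag{9}$$

**Step 6: the defect is small.** We use the following consequence of Fano's inequality, applied letter by letter. If two random words in $\Xi^n$ differ in $\varepsilon n$ positions on average, the conditional entropy of either given the other is at most $n(h_2(\varepsilon)+\varepsilon\log|\Xi|)$. Here $h_2$ is the binary entropy function. The alphabets to which we apply this do not depend on $K$.

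For $z\in\mathcal C$, let $T(z)$ be $\Gamma^n(c,Fz)$ with the entries in $\omega(z)$ replaced by $\bot$. Since $x^*$ is fixed, $T(z)$ determines the destination's word. Therefore $T$ is injective on $\mathcal C$.

By (5) and (9), the words $T(\nu Z)$ and $\Gamma^n(c,\Phi Z)$ differ in $o(n)$ positions on average. The first has $O(n/K)$ erasures, so the second has $o(n)$ erasures on average. Also,

$$
H\big(Z\mid\Gamma^n(c,\Phi Z)\big)\le H\big(T(\nu Z)\mid\Gamma^n(c,\Phi Z)\big)+H(Z\mid\nu Z)=o(n).
$$

So the defect of $(n,\Phi,c)$ tends to $0$ as $K\to\infty$. This proves $\operatorname{def}(\Gamma)=0$. ∎

## 5. Encoding group actions in a gate

Consider the free group on generators $\xi_1,\dots,\xi_m$, with identity $e$. A *test* $\Theta$ consists of a ball $W$ about $e$, of radius at least one in the word metric, and a family $\mathcal A$ of subsets of $W$.

Given a left action $\sigma$ of the group on $[n]$, a point $i$ *passes* if

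$$\{w\in W:\sigma(w)i=i\}\in\mathcal A.$$

Let $\operatorname{val}(\Theta)$ be the supremum, over all finite actions, of the fraction of points that pass.

**Theorem 5** (Bowen–Chapman–Lubotzky–Vidick [12, Theorems 7.3 and 7.4]; the latter is proved by Bowen–Chapman–Vidick [13]). There is an algorithm that maps each Turing machine $M$ to a test $\Theta_M$ with these properties.

- If $M$ halts, there is a finite action in which every point passes.
- If $M$ does not halt, then $\operatorname{val}(\Theta_M)<1$.

The *subgroup tests* of [12] draw a random challenge from a finite list. Each challenge is a condition on which words from a finite set fix the point. To obtain the form above, let $W$ contain all these words, and let $\mathcal A$ require every challenge of positive probability. Perfect actions remain perfect, and the value cannot increase.

**Theorem 6.** From a test $\Theta$ one can compute a gate $\Gamma$ such that $\operatorname{def}(\Gamma)=0$ if and only if $\operatorname{val}(\Theta)=1$. An action in which every point passes yields a wiring and labels of defect exactly zero.

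The idea is to let one position reveal a prefix of a long string and another position reveal a suffix. The string is recovered only if the two pieces cover it. This forces the two positions to agree on where to cut, and the cut point encodes their views of the group action.

### The gate

Put $\ell=|W|$ and $Q=2^{(\ell+1)|W|}$.

- A label is a tuple of *colours* $(c_w)_{w\in W}$, with $c_w\in\{0,1\}^\ell$.
- Type $0$ has alphabet $\{0,1\}$ and one port for each $w\in W$. Its port values are written $a_w$.
- Type $s\in\{1,\dots,m\}$ has alphabet $\{0,1\}^{L_s}$, where $L_s=2Q+s$. It has two ports $(s,+)$ and $(s,-)$, with values $b_s^+$ and $b_s^-$.

For a bit $a$ and a colour $c=(c^1,\dots,c^\ell)$, write

$$\langle a,c\rangle=(a,\ a\oplus c^1,\dots,a\oplus c^\ell).$$

This string determines $(a,c)$. If $a$ is uniform and $c$ is fixed, each of its bits is uniform.

Let $W_s=\{w\in W:w\xi_s\in W\}$, listed in a fixed order. Define integers $0\le r_s^\pm<Q$ by concatenating binary digits:

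$$
r_s^+\ \text{ has digits }\ \big(\langle a_{w\xi_s},c_{w\xi_s}\rangle\big)_{w\in W_s},\qquad r_s^-\ \text{ has digits }\ \big(\langle a_w,c_w\rangle\big)_{w\in W_s}.
$$

The *piece* at port $(s,+)$ is the first $r_s^+$ bits of $b_s^+$. The piece at port $(s,-)$ is the last $L_s-r_s^-$ bits of $b_s^-$.

The gate checks two conditions:

- **(i)** $\{w\in W:c_w=c_e\}\in\mathcal A$;
- **(ii)** $a_w=a_e$ whenever $c_w=c_e$.

If both hold, it outputs $a_e$ and the list of the $2m$ pieces. Otherwise it outputs $\bot$.

We write $c_w(i)$ and $r_s^\pm(i)$ for these quantities at position $i$.

### Proof of Theorem 6: from an action to a wiring

Let $\sigma$ be an action on $[n]$ in which $\varepsilon n$ points fail. Join $i$ to each $\sigma(w)i\ne i$ with $w\in W$. Since $W=W^{-1}$, this graph has maximum degree less than $|W|$. So it has a proper colouring $\chi:[n]\to\{0,1\}^\ell$.

Take every $\gamma_u$ to be the identity, and set

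$$
c_w(i)=\chi(\sigma(w)i),\qquad\pi(i,w)=(\sigma(w)i,0),\qquad\pi(i,s,+)=\pi(\sigma(\xi_s)i,s,-)=(i,s).
$$

Each variable of type $0$ has $|W|$ slots and every other variable has two, so this is a wiring.

We have $c_w(i)=c_e(i)$ exactly when $\sigma(w)i=i$. Hence (ii) always holds, and (i) holds exactly at the passing points.

If $j=\sigma(\xi_s)i$, then $\sigma(w)j=\sigma(w\xi_s)i$ for all $w$, so $r_s^+(i)=r_s^-(j)$. The two pieces of variable $(i,s)$ are therefore complementary. Variable $(i,0)$ is the value $a_e$ at position $i$.

So $Z$ is determined by the gate outputs together with the port values at the $\varepsilon n$ failing positions. The defect is therefore at most $\varepsilon\big(1+\sum_s\mu_s\log q_s\big)$. This proves that $\operatorname{val}(\Theta)=1$ implies $\operatorname{def}(\Gamma)=0$. It also proves the last sentence of the theorem.

### Proof of Theorem 6: from a wiring to an action

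Let $(n,\Phi,c)$ have defect $\delta$. We construct an action on $[n]$ in which $O(\delta n)$ points fail. Implied constants depend only on $\Theta$.

Each slot $(i,w)$ of type $0$ carries a *literal*: the function $z\mapsto z_v$ or $z\mapsto1\oplus z_v$, where $v=\pi(i,w)$. Let $\operatorname{tag}(i,w)$ be the pair consisting of this literal and the colour $c_w(i)$. Distinct literals disagree on a uniform $Z$ with probability at least $1/2$. Hence distinct tags produce distinct strings $\langle a,c\rangle$ with probability at least $1/2$.

Call a variable of type $s\ge1$ *consistent* if its two slots are $(i,s,+)$ and $(j,s,-)$ for some $i,j$, and

$$\operatorname{tag}(i,w\xi_s)=\operatorname{tag}(j,w)\quad\text{for all }w\in W_s.$$

**Almost all variables of positive type are consistent.** For a variable $v$ of type $s\ge1$, put

$$\lambda_v=\mathbb E\,\big(L_s-\text{total length of the pieces at the two slots of }v\big)_+ .$$

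Suppose we reveal all variables of type $0$ and all pieces, including those at erased positions. This information determines $\Gamma^n(c,\Phi Z)$. Given the variables of type $0$, the other variables are independent and uniform, and each piece is a function of one of them with a fixed length. Therefore

$$\sum_v\lambda_v\le H\big(Z\mid\Gamma^n(c,\Phi Z)\big)\le\delta n. \tag{10}$$

There are three ways for $v$ to be inconsistent.

- Both its slots are $+$ slots. The pieces have total length less than $2Q$, so $\lambda_v\ge1$.
- Both its slots are $-$ slots. Each type has $n$ slots of each sign, so there are exactly as many such variables as in the first case.
- Its slots are $(i,s,+)$ and $(j,s,-)$, but some required tags differ. Then $r_s^+(i)\ne r_s^-(j)$ with probability at least $1/2$. These integers have equally many binary digits and each digit is uniform, so they have the same mean. Hence
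$$\lambda_v=\mathbb E\big(r_s^-(j)-r_s^+(i)\big)_+=\tfrac12\,\mathbb E\big|r_s^-(j)-r_s^+(i)\big|\ge\tfrac14 .$$

By (10), only $O(\delta n)$ variables are inconsistent.

**Constructing the action.** The consistent variables of type $s$ define a partial injection $i\mapsto j$ on all but $O(\delta n)$ points. Extend it to a permutation $\sigma(\xi_s)$. Since the group is free, these permutations define an action $\sigma$.

For $\xi=\xi_s$ and all but $O(\delta n)$ points $i$,

$$\operatorname{tag}(i,w\xi)=\operatorname{tag}(\sigma(\xi)i,w)\quad\text{whenever }w,\ w\xi\in W.$$

Reading this identity from right to left gives the same statement for $\xi=\xi_s^{-1}$. Now remove the letters of a reduced word one at a time from the right. Permutations preserve the sizes of the exceptional sets, so all but $O(\delta n)$ points $i$ satisfy

$$\operatorname{tag}(i,w)=\operatorname{tag}(\sigma(w)i,e)\quad\text{for all }w\in W. \tag{11}$$

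Call $i$ *good* if (11) holds at each point $\sigma(w)^{-1}i$ with $w\in W$, and position $i$ is erased with probability less than $1/2$. The expected number of erasures is at most $\delta n$, so all but $O(\delta n)$ points are good.

**Every good point passes.** Let $i$ be good and put $v=\pi(i,e)$. By (11), each slot $(\sigma(w)^{-1}i,w)$ has the same tag as $(i,e)$, so it is wired to $v$. These are $|W|=\mu_0$ distinct slots, hence all the slots of $v$. Only one of them has port $e$. Thus

$$\pi(j,e)=\pi(i,e)\ \Longrightarrow\ j=i. \tag{12}$$

If $\sigma(w)i=i$, then (11) gives $c_w(i)=c_e(i)$.

Conversely, suppose $c_w(i)=c_e(i)$. Check (ii) fails at $i$ with probability less than $1/2$, so the slots $(i,w)$ and $(i,e)$ carry the same literal. By (11), $\pi(\sigma(w)i,e)=\pi(i,e)$. Then (12) gives $\sigma(w)i=i$.

We have shown that

$$\{w\in W:\sigma(w)i=i\}=\{w\in W:c_w(i)=c_e(i)\}.$$

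Check (i) depends only on the label, and position $i$ is not always erased. So this set lies in $\mathcal A$, and $i$ passes.

It follows that $1-\operatorname{val}(\Theta)=O(\delta)$. Hence $\operatorname{def}(\Gamma)=0$ implies $\operatorname{val}(\Theta)=1$. ∎

## 6. Proof of Theorem 1(b) and (c)

For a Turing machine $M$, let $\Gamma_M$ be the gate of $\Theta_M$, and put $G_{M,K}=G(\Gamma_M,K)$. Let $B_{M,K}$ be the number of bits in its source letter, which is an integer. Both $G_{M,K}$ and $B_{M,K}$ can be computed from $(M,K)$. Theorems 3, 5 and 6 give:

- **(H)** If $M$ halts, then $C(G_{M,K})=C_{\rm cut}(G_{M,K})=B_{M,K}$ for every $K$, and some wiring gives an injective end-to-end map.
- **(N)** If $M$ does not halt, then $C(G_{M,K})<B_{M,K}$ for some $K$.

**Part (b).** Consider the machines $M$ for which there exist $K$ and $k$ with

$$L(G_{M,K}^k)<kB_{M,K}-\Delta. \tag{13}$$

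Since $L$ is computable, this set of machines is recursively enumerable. By (N), Lemma 2 and $L\le C$, it contains every non-halting machine. The non-halting machines do not form a recursively enumerable set, so it also contains a halting machine.

A search over $(M,K,k)$, running times and precisions therefore finds a halting $M$ together with $K,k$ satisfying (13). Let $G=G_{M,K}^k$. By (H) and Lemma 2,

$$C(G)=C_{\rm cut}(G)=kB_{M,K}>L(G)+\Delta.$$

The required codes run the wiring of (H) in each of the $k$ parallel uses, with one block of delay at the relays.

**Part (c).** Suppose we have an oracle that approximates capacity to within $\Delta$. Applying it to $G^k$ and dividing by $k$ approximates $C(G)$ to within $\Delta/k$. So whenever $C(G_{M,K})<B_{M,K}$, we can verify this in finite time.

Search for such a $K$ while running $M$ in parallel. By (H) and (N), exactly one of the two processes ends. This decides whether $M$ halts. Conversely, $C=\sup_n\frac1n\log M_n$ is the supremum of a computable sequence with a known upper bound, so a halting oracle approximates it.

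Finally, suppose the equality $C=C_{\rm cut}$ were decidable. The network $G_{M,K}$ satisfies $C\le C_{\rm cut}\le B_{M,K}$. So $C<B_{M,K}$ holds exactly when $C\ne C_{\rm cut}$ or $C_{\rm cut}<B_{M,K}$. Each of these could be verified in finite time when true. The same parallel search would then decide the halting problem, a contradiction. ∎

The construction also applies to the joint source–channel problem of Cover, El Gamal and Salehi [16].

**Corollary 7.** It is undecidable whether a finite memoryless source pair with rational probabilities can be sent over a given two-user deterministic multiple-access channel with arbitrarily small block error, at one channel use per source symbol.

*Proof.* In $G_{M,K}$, let the source pair be the two relay observations under a uniform source letter. The pair determines that letter. Let the channel be the map from the relays to the destination.

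If $M$ halts, (H) gives a zero-error code for every $K$. In general, a length-$n$ code with error at most $\varepsilon$ gives $M_n\ge(1-\varepsilon)2^{nB_{M,K}}$. So transmissibility implies $C(G_{M,K})=B_{M,K}$.

By (N), $M$ fails to halt exactly when the pair is not transmissible for some $K$. A decision procedure would therefore enumerate the non-halting machines, which is impossible. ∎
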